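# Hyperbolic 3-manifolds with arbitrary convex boundary

Claude

*Autonomous unpublished manuscript*

**Abstract.** Schlenker proved that a compact hyperbolic 3-manifold with smooth, strictly convex boundary is determined by the induced metric on its boundary. We remove both smoothness and strict convexity. We also show that every Alexandrov metric of curvature ≥ −1 on the boundary has exactly one convex realization. Uniqueness follows from a rigidity theorem for unbounded convex sets in hyperbolic space, which we prove by counting fixed points. That theorem also applies to convex cores with cusps or degenerate ends, and it shows that a quasicircle is determined by the gluing map of its convex hull.

## 1. Introduction

A hyperbolic 3-manifold has *convex boundary* if it is locally isometric to closed convex subsets of $\mathbb H^3$ with nonempty interior. No smoothness is assumed. The boundary carries the induced path metric. An *intrinsic isometry* between surfaces is a homeomorphism that preserves the lengths of paths.

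### 1.1. Previous results

Let $M$ be a compact 3-manifold with nonempty boundary that admits such a metric.

- **The ball.** Alexandrov [Al] realized every boundary metric of curvature $\ge-1$. Uniqueness is due to Pogorelov [Po] and Milka [Mi].
- **Smooth, strictly convex boundary.** Labourie [La] realized every smooth metric of curvature $>-1$ on $\partial M$. Schlenker [Sc, Theorem 0.1] proved uniqueness.
- **Nonsmooth boundary.** Slutskiy [Sl] realized Alexandrov metrics when $M$ is a closed surface times an interval. Prosanov proved uniqueness among Fuchsian manifolds [P1]. For general $M$ he realized hyperbolic cone-metrics, with uniqueness for "controllably polyhedral" boundaries and for polyhedral convex cores [P2].
- **Convex cores.** Dular and Schlenker [DS] recently proved Thurston's conjecture that a convex cocompact manifold is determined by the metric on the boundary of its convex core. They also proved infinitesimal rigidity for non-Fuchsian cores and for smooth convex boundaries.

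For unbounded convex subsets of $\mathbb H^3$, rigidity is known when the ideal boundary has zero length (Luo–Luo–Rao [LLR]), or has countably many components, each a point or a round disc (Zhao [Zh]). Bonsante, Danciger, Maloni and Schlenker [BDMS] proved existence theorems when the ideal boundary is a quasicircle.

Rigidity for arbitrary convex boundary has been expected (see [P1, §1.2]), but to our knowledge it has remained open.

### 1.2. Results

**Theorem A.** *Let $M_1,M_2$ be compact connected hyperbolic 3-manifolds with nonempty convex boundary. Let $\varphi:M_1\to M_2$ be a homeomorphism that restricts to an intrinsic isometry $\partial M_1\to\partial M_2$. Then $\varphi$ is homotopic, relative to the boundary, to an isometry.*

In the orientable case, "homotopic" can be replaced by "isotopic" [Wa, Theorem 7.1].

We use the Klein model, so $\mathbb H^3$ is the open unit ball $B\subset\mathbb R^3$, with boundary $\mathbb S^2$. A *convex set* will mean a closed convex set $C\subsetneq\mathbb H^3$ of dimension 2 or 3. Let $\overline C$ be its closure in $\mathbb R^3$, and let $\Lambda=\overline C\cap\mathbb S^2$ be its ideal boundary. Define a topological sphere $\widehat S$ as follows.

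- If $\dim C=3$, then $\widehat S$ is the boundary of $\overline C$ in $\mathbb R^3$.
- If $\dim C=2$, then $\widehat S$ consists of the two sides of the disc $\overline C$, glued along its relative boundary, the *rim*.

Orient $\widehat S$ by the outward direction, and let $\iota:\widehat S\to\overline B$ be the natural map. We omit $\iota$ when no confusion can arise. Put $S=\widehat S\setminus\Lambda$. The length of a path in $S$ is the hyperbolic length of its image. This defines a path metric $d_S$, infinite between different components. The letter $d$ denotes distance in $\mathbb H^3$.

Let $M$ be a compact connected orientable 3-manifold with nonempty boundary that admits a hyperbolic metric with convex boundary. A *realization* of a path metric $m$ on $\partial M$ is a triple $(\rho,C,j)$, where:

- $\rho:\pi_1M\to\mathrm{Isom}^+(\mathbb H^3)$ is discrete and faithful;
- $C$ is a $\rho$-invariant convex set with compact quotient;
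- $j:(\partial\widetilde M,m)\to S$ is an equivariant intrinsic isometry.

**Theorem B.** *A path metric $m$ on the surface $\partial M$ has a realization if and only if it has curvature $\ge-1$ in the sense of Alexandrov. The realization is unique up to isometries of $\mathbb H^3$.*

*If $\dim C=3$, then $m$ is induced by a hyperbolic metric on $M$ with convex boundary, unique up to isotopy relative to $\partial M$. If $\dim C=2$, there is no such metric.*

The flat case is unavoidable, as it is in Alexandrov's theorem. It includes Fuchsian convex cores.

Both uniqueness statements come from the following theorem, which involves no group. We write $\mathcal H^k$ for Hausdorff measure.

**Theorem C.** *Let $C_1,C_2$ be convex sets. Let $f:\widehat S_1\to\widehat S_2$ be a homeomorphism that restricts to an intrinsic isometry $S_1\to S_2$. Let $U$ be the interior of $\Lambda_1$ in $\mathbb S^2$, possibly empty. Assume that:*

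1. *$f$ is conformal or anticonformal on $U$;*
2. *the graph $\{(\xi,f(\xi)):\xi\in\Lambda_1\setminus U\}\subset\mathbb S^2\times\mathbb S^2$ has zero $\mathcal H^2$-measure.*

*Then $f$ is induced by an isometry of $\mathbb H^3$ taking $C_1$ to $C_2$.*

*Both assumptions hold if $\Lambda_1,\Lambda_2$ have zero area and $f|_{\Lambda_1}$ is quasisymmetric.*

Some compatibility at infinity is necessary, since the convex hulls of any two Jordan curves have intrinsically isometric boundaries.

The next corollary extends the uniqueness theorem of [DS] to groups with cusps and degenerate ends.

**Corollary D.** *Let $\Gamma_1$ be a finitely generated, torsion-free, nonelementary Kleinian group whose limit set is not $\mathbb S^2$. Let $\Gamma_2=F\Gamma_1F^{-1}$ be a quasiconformal deformation, and let $C_i$ be the convex hull of the limit set of $\Gamma_i$. Then every intrinsic isometry $S_1\to S_2$ that is equivariant for $\gamma\mapsto F\gamma F^{-1}$ is induced by an isometry of $\mathbb H^3$ that agrees with $F$ on $\Lambda_1$.*

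For $K\in[-1,0)$, an oriented quasicircle is the ideal boundary of a convex set bounded by two discs of constant curvature $K$. For $K=-1$ this set is the convex hull. Isometric parametrizations of the two discs extend to the circle at infinity, where they differ by a quasisymmetric homeomorphism, the *gluing map*. Normalize quasicircles to pass through $0,1,\infty$ in that order, and parametrizations to fix these points. It is proved in [BDMS] that every normalized quasisymmetric homeomorphism is a gluing map.

**Corollary E.** *For every $K\in[-1,0)$, a normalized quasicircle is determined by its gluing map. Thus the correspondence of [BDMS] is a bijection onto universal Teichmüller space.*

We do not address Schlenker's dual theorem on the third fundamental form.

### 1.3. Method

Move $C_2$ by an isometry, and look for points $x\in S_1$ such that $f(x)$ lies on an outward normal to $C_1$ at $x$, or $x$ lies on an outward normal to $C_2$ at $f(x)$. Each such point gives an attracting fixed point of a map. A degree count shows that there are at most two. If $f$ changes the distance in $\mathbb H^3$ between some pair of points, we find a position with three.

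Three-point normalization and fixed point indices were used for circle domains by He and Schramm [HS]. Our argument is also a nonlinear counterpart of the index arguments for infinitesimal bendings in [Ve] and [Sc]. The proof of Theorem C uses no earlier rigidity theorem for convex surfaces.

## 2. The nearest-point retraction

Let $C$ be a convex set. Nearest-point projection onto $C$ extends to a continuous retraction $\pi:\overline B\to\overline C$, which sends $\overline B\setminus\overline C$ into $\iota(S)$ [EM, Chapter 1].

Let $E$ be $\mathbb R^3\setminus\overline C$ with $\widehat S$ attached as its boundary. When $\dim C=2$, this is $\mathbb R^3$ cut open along $\overline C$. In both cases $E$ is homeomorphic to $\mathbb S^2\times[0,\infty)$.

Define a continuous retraction $r:E\to\widehat S$ as follows. For $z\in\overline B\setminus\overline C$, put $r(z)=\pi(z)$. If $\dim C=2$ and $\pi(z)$ is off the rim, take the side facing $z$. For $|z|>1$, put $r(z)=r(z/|z|)$.

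A *normal ray* at $x\in S$ is a unit-speed geodesic ray $\alpha$ starting at $x$ with $r(\alpha(t))=x$ for all $t>0$. Every $x\in S$ has one, orthogonal to a support plane. Note that $d(\alpha(t),C)=t$.

We need a quantitative form of the Busemann–Feller lemma.

**Lemma 2.1.** *If $\alpha,\beta$ are normal rays at $x,y\in S$, then for $s,t\ge0$,*
$$\cosh d(\alpha(s),\beta(t))-1\ \ge\ \cosh s\,\cosh t\,\bigl(\cosh d(x,y)-1\bigr).$$

*Proof.* We may assume $\ell=d(x,y)>0$. Work in the hyperboloid model. Let $e,e'$ be the unit tangents at $x,y$ to the geodesic directed from $x$ to $y$. By convexity,
$$\alpha'(0)=-ae+v,\qquad \beta'(0)=be'+w,$$
where $a,b\ge0$, and $v,w$ are orthogonal to both $x$ and $y$ and have norm at most 1. Hence
$$\langle\alpha'(0),y\rangle\le0,\qquad \langle x,\beta'(0)\rangle\le0,\qquad \langle\alpha'(0),\beta'(0)\rangle=-ab\cosh\ell+\langle v,w\rangle\le1.$$
Expanding $-\langle\alpha(s),\beta(t)\rangle$ gives
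$$\cosh d(\alpha(s),\beta(t))\ge\cosh s\cosh t\cosh\ell-\sinh s\sinh t.$$
The right side equals $\cosh s\cosh t\,(\cosh\ell-1)+\cosh(s-t)$. ∎

The lemma has three immediate consequences.

- **(R1)** If a path in $\mathbb H^3$ stays at distance at least $t>0$ from $C$, then $r$ multiplies its length by at most $1/\cosh t$.
- **(R2)** If $d(x,y)>0$, then $d(\alpha(s),\beta(t))-s-t$ is bounded for $s,t\ge0$. The upper bound is the triangle inequality.
- **(R3)** If $d(x,y)>0$ and $s>0$, then $d(\alpha(s),y)>d(x,y)$.

## 3. Proof of Theorem C

After reflecting $C_2$ if necessary, we may assume that $f$ preserves orientation. It is then holomorphic on $U$. Put $G=\mathrm{Isom}^+(\mathbb H^3)$, and define
$$g_1=\iota\circ f\circ r_1:\mathbb H^3\setminus C_1\to\mathbb H^3,\qquad g_2=\iota\circ f^{-1}\circ r_2:\mathbb H^3\setminus C_2\to\mathbb H^3.$$

A *contact* of $A\in G$ is either a fixed point $z$ of $Ag_1$ or a fixed point $w$ of $A^{-1}g_2$. Contacts of different kinds are regarded as distinct. The *foot* of the contact is the point $r_1(z)$, respectively $f^{-1}r_2(w)$, of $S_1$.

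### 3.1. There are at most two contacts

**Lemma 3.1.** *A contact of $A$ is an isolated fixed point of index $+1$. Any given neighbourhood of it contains a contact of $A'$ of the same kind, for all $A'$ sufficiently close to $A$.*

*Proof.* By symmetry, consider a fixed point $z$ of $Ag_1$. Let $D$ be a closed hyperbolic ball about $z$, of radius $\varepsilon$, disjoint from $C_1$. Apply (R1) to segments in $D$. Since $f$ preserves lengths, $g_1|_D$ is $k$-Lipschitz for some $k<1$.

Thus $Ag_1$ maps $D$ into its interior, and $z$ is its only fixed point there. Since $D$ is convex in $\mathbb R^3$, the homotopy
$$u\mapsto u-\bigl((1-t)Ag_1(u)+tz\bigr),\qquad 0\le t\le1,$$
has no zero on $\partial D$. So $u\mapsto u-Ag_1(u)$ has local degree $+1$ at $z$.

If $d(A'g_1(z),z)\le(1-k)\varepsilon$, then $A'g_1$ is a contraction of $D$ into itself, and so has a fixed point in $D$. ∎

**Lemma 3.2.** *For almost every $A\in G$:*

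1. *$A\iota f(x)\ne\iota x$ for every $x\in\widehat S_1\setminus U$;*
2. *$(Af)'(\xi)\ne1$ at every fixed point $\xi\in U$ of $Af$.*

*Proof.* Let $Y$ be $\mathbb H^3$ or $\mathbb S^2$, let $k=\dim Y$, and let $Z\subset Y\times Y$ satisfy $\mathcal H^k(Z)=0$. We claim that
$$\{A\in G: Ay=x\text{ for some }(x,y)\in Z\}$$
has measure zero. Indeed, $\{(x,y,A):Ay=x\}$ is a smooth fibre bundle over $Y\times Y$ with fibres of dimension $6-k$. The part over $Z$ is locally $Z\times\mathbb R^{6-k}$, so it is $\mathcal H^6$-null. Its projection to the 6-dimensional group $G$ is therefore null.

For $Y=\mathbb S^2$, apply the claim to the graph of $f$ over $\Lambda_1\setminus U$.

For $Y=\mathbb H^3$, apply it to $Z=\{(\iota x,\iota f(x)):x\in S_1\}$. This set is the image of $\{z:d(z,C_1)=1\}$ under the locally Lipschitz map $(\pi_1,g_1)$. That level set bounds a convex set, so it has zero volume. Hence $\mathcal H^3(Z)=0$. This proves (1).

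The map $(A,\xi)\mapsto(\xi,Af(\xi))$ is a submersion $G\times U\to U\times\mathbb S^2$. By parametric transversality, the graph of $Af|_U$ is transverse to the diagonal for almost every $A$. This is (2). ∎

**Proposition 3.3.** *Every $A\in G$ has at most two contacts.*

*Proof.* By Lemma 3.1, having at least three contacts is an open condition on $A$. So we may assume that $A$ satisfies Lemma 3.2. Replacing $(C_2,f)$ by $(AC_2,Af)$, we may also assume that $A$ is the identity.

Glue $E_1$ to $E_2$ along $f$, obtaining $W\cong\mathbb S^2\times\mathbb R$. Give $E_1$ the orientation of $\mathbb R^3$, and give $E_2$ the opposite orientation. These orient $W$, because $f$ preserves orientation. Using subtraction in $\mathbb R^3$, define $\Psi:W\to\mathbb R^3$ by
$$\Psi(z)=z-f(r_1(z))\quad(z\in E_1),\qquad \Psi(w)=f^{-1}(r_2(w))-w\quad(w\in E_2).$$
At a point $x\sim f(x)$ of the gluing sphere, both formulas give $x-f(x)$. So $\Psi$ is continuous.

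*The total degree is 2.* We have $|\Psi(z)-z|\le1$ on $E_1$ and $|\Psi(w)+w|\le1$ on $E_2$. Hence all zeros lie in the compact part of $W$ bounded by the two spheres of radius 2.

On the first sphere, $\Psi$ is homotopic in $\mathbb R^3\setminus\{0\}$ to the identity, and it contributes $+1$. On the second it is homotopic to the antipodal map, which has degree $-1$. Since the orientation of $E_2$ was reversed, this sphere also contributes $+1$.

*Every zero is isolated and has local degree $+1$.* There are three cases.

(a) Let $z$ be a zero in the interior of $E_1$. Then $z=f(r_1(z))$ lies in $\overline B\setminus\overline C_1$. Therefore $r_1(z)\in S_1$, and so $z\in\mathbb H^3$. Thus these zeros are exactly the fixed points of $g_1$, and Lemma 3.1 applies.

(b) In the same way, the zeros in the interior of $E_2$ are exactly the fixed points of $g_2$. Near them $\Psi=-(\mathrm{id}-g_2)$. The factor $(-1)^3$ cancels the reversal of orientation, so the local degree is again $+1$.

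(c) By Lemma 3.2, a zero on the gluing sphere is a fixed point $\xi_0\in U$ of $f$, with $f'(\xi_0)\ne1$. Both $\overline C_i$ contain the convex hull of a spherical cap about $\xi_0$, so both coincide with $\overline B$ near $\xi_0$.

Parametrize $W$ near this zero by sending $(\xi,t)$ to $(1+t)\xi\in E_1$ for $t\ge0$, and to $(1-t)f(\xi)\in E_2$ for $t\le0$. On both sides,
$$\Psi(\xi,t)=\xi-f(\xi)+t\xi_0+o(|t|)\qquad\text{as }(\xi,t)\to(\xi_0,0).$$
So $\Psi$ is differentiable at $(\xi_0,0)$, with derivative $(v,\tau)\mapsto v-df(v)+\tau\xi_0$. The orientation of $W$ there is given by $(v,\tau)\mapsto v+\tau\xi_0$. The Jacobian is therefore $|1-f'(\xi_0)|^2>0$.

It follows that $\Psi$ has exactly two zeros. The contacts are among them. ∎

### 3.2. Producing three contacts

**Proposition 3.4.** *For all $x,y\in S_1$, we have $d(f(x),f(y))=d(x,y)$.*

*Proof.* Take $x_1,x_2,x_3\in S_1$, and put $y_i=f(x_i)$. Assume that the $x_i$ are distinct as points of $\mathbb H^3$, and likewise the $y_i$. Such triples are dense, because $\iota$ is at most two-to-one. So it suffices to prove $d(x_i,x_j)=d(y_i,y_j)$ for them.

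Choose normal rays $\alpha_i$ to $C_1$ at $x_i$, and $\beta_i$ to $C_2$ at $y_i$. For $t\in\mathbb R$, put
$$a_i(t)=\alpha_i(\max(t,0)),\qquad b_i(t)=\beta_i(\max(-t,0)).$$
We will use the following observation:

$(\ast)$ *If $t\ne0$ and $Ab_i(t)=a_i(t)$, then $A$ has a contact with foot $x_i$.*

Indeed, for $t>0$ the point $\alpha_i(t)$ is fixed by $Ag_1$. For $t<0$ the point $\beta_i(-t)$ is fixed by $A^{-1}g_2$.

Define $\Phi:\mathbb R^3\to\mathbb R^3$ by
$$\Phi_{ij}(s)=d\bigl(a_i(s_i),a_j(s_j)\bigr)-d\bigl(b_i(s_i),b_j(s_j)\bigr),\qquad i<j.$$
By (R2), $\Phi=L+P$, where $P$ is bounded and continuous, and
$$L(s)=(s_1+s_2,\ s_1+s_3,\ s_2+s_3).$$
The linear map $L$ is invertible. Brouwer's theorem gives a fixed point $s$ of $-L^{-1}P$, and then $\Phi(s)=0$.

The triples $(a_i(s_i))$ and $(b_i(s_i))$ are thus congruent. Three points lie in a plane, so the congruence can be chosen to preserve orientation. We obtain $A\in G$ with
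$$Ab_i(s_i)=a_i(s_i),\qquad i=1,2,3.$$
We claim that $s=0$. Otherwise, after relabelling, one of three cases holds.

*Case 1: all $s_i$ are nonzero.* By $(\ast)$, $A$ has three contacts.

*Case 2: $s_1,s_2\ne0$ and $s_3=0$.* Then $Ay_3=x_3$. For small $\varepsilon>0$, choose $A'$ close to $A$ with $A'y_3=\alpha_3(\varepsilon)$. By $(\ast)$, $A'$ has a contact with foot $x_3$. By Lemma 3.1, it also has contacts with feet near $x_1$ and near $x_2$.

*Case 3: $s_1\ne0$ and $s_2=s_3=0$.* Then $Ay_2=x_2$ and $Ay_3=x_3$. Consider the continuous functions
$$\varepsilon\mapsto d(\alpha_2(\varepsilon),x_3),\qquad \delta\mapsto d(y_2,\beta_3(\delta)).$$
They have the same value at 0, and by (R3) both exceed that value at positive arguments. By the intermediate value theorem, they take equal values at some arbitrarily small $\varepsilon,\delta>0$. Hence there is $A'$, arbitrarily close to $A$, with
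$$A'y_2=\alpha_2(\varepsilon),\qquad A'\beta_3(\delta)=x_3.$$
By $(\ast)$, $A'$ has contacts with feet $x_2$ and $x_3$. By Lemma 3.1, it has another with foot near $x_1$.

Each case contradicts Proposition 3.3. So $s=0$, and $\Phi(0)=0$ is the required equality of distances. ∎

### 3.3. End of the proof

A distance-preserving map between subsets of $\mathbb H^3$ extends to an isometry. So Proposition 3.4 gives an isometry $T$ with $T\iota=\iota f$ on $S_1$.

The map $\iota$ is injective on $S_i$ exactly when $\dim C_i=3$, so the two dimensions agree. A convex set is determined by its dimension and by $\iota(S)$, except that a plane bounds two half-spaces. Composing $T$ with a reflection in that case if necessary, we have $TC_1=C_2$. Then $h=T^{-1}f$ is a homeomorphism of $\widehat S_1$, with $\iota h=\iota$ on $S_1$.

If $\dim C_1=2$, then $h$ is the identity or exchanges the two sides. The exchange is induced by a reflection, so we are done.

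If $\dim C_1=3$, then $h$ is the identity on the closure of $S_1$. This closure contains $\Lambda_1\setminus U$, by continuity of $\pi_1$. Also $h$ preserves orientation, so it is holomorphic on $U$. Choose a complex coordinate $\zeta$ with $\infty\notin\Lambda_1$. The function $h(\zeta)-\zeta$ vanishes on $\partial U$, hence on $U$ by the maximum principle. So $h$ is the identity.

The last sentence of Theorem C follows from the next lemma.

**Lemma 3.5.** *A quasisymmetric homeomorphism $h:\Lambda_1\to\Lambda_2$ between compact subsets of $\mathbb S^2$ of zero area has $\mathcal H^2$-null graph.*

*Proof.* There is $c\ge1$ such that $|x-y|\le|x-z|$ implies $|h(x)-h(y)|\le c\,|h(x)-h(z)|$. Take a maximal $\varepsilon$-separated set $\{x_j\}\subset\Lambda_1$, and put
$$\delta_j=\sup\{|h(y)-h(x_j)|:y\in\Lambda_1,\ |y-x_j|\le\varepsilon\}.$$
For $j\ne k$ we have $|h(x_j)-h(x_k)|\ge\max(\delta_j,\delta_k)/c$. So the open caps of radius $\delta_j/2c$ about the points $h(x_j)$ are disjoint. The open caps of radius $\varepsilon/2$ about the $x_j$ are also disjoint.

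As $\varepsilon\to0$, these two families lie in shrinking neighbourhoods of $\Lambda_2$ and $\Lambda_1$, whose areas tend to 0. Hence $\sum_j(\varepsilon^2+\delta_j^2)\to0$. The graph is covered by sets of diameters at most $2(\varepsilon+\delta_j)$, so it is null. ∎

## 4. Applications of Theorem C

### 4.1. Compact manifolds

**Proposition 4.1.** *Let $\rho_1,\rho_2$ be discrete faithful representations of a torsion-free group $\Gamma$ in $\mathrm{Isom}(\mathbb H^3)$. Suppose they preserve convex sets $C_1,C_2$ with compact quotients. Then every equivariant intrinsic isometry $f:S_1\to S_2$ is induced by an isometry $T$ with $TC_1=C_2$ and $T\rho_1T^{-1}=\rho_2$.*

*Proof.* Choose $o_i\in C_i$. By the Švarc–Milnor lemma, the map $\rho_1(\gamma)o_1\mapsto\rho_2(\gamma)o_2$ extends to a quasi-isometry $q:C_1\to C_2$. It has a quasisymmetric boundary homeomorphism $h:\Lambda_1\to\Lambda_2$ [BS, §6].

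By equivariance and cocompactness, $f$ is at bounded distance from $q$. So $f$ and $h$ together form a continuous bijection $\widehat S_1\to\widehat S_2$, hence a homeomorphism.

The $\Lambda_i$ are limit sets of convex cocompact groups and differ from $\mathbb S^2$, so they have zero area [Ah]. Theorem C now gives $T$. The isometries $T\rho_1(\gamma)T^{-1}$ and $\rho_2(\gamma)$ preserve $C_2$ and induce the same map on $S_2$, so they are equal. ∎

Applied to $f=j_2j_1^{-1}$, this proves the uniqueness of realizations in Theorem B.

*Proof of Theorem A.* The universal cover of $M_i$ develops isometrically onto a 3-dimensional convex set $C_i$ [CEG, §I.1.4]. Lift $\varphi$ to $\widetilde\varphi:C_1\to C_2$. Proposition 4.1 gives an equivariant isometry $T:C_1\to C_2$ that equals $\widetilde\varphi$ on $S_1$. The geodesic homotopy from $\widetilde\varphi$ to $T$ stays in $C_2$, is equivariant, and is stationary on $S_1$. It descends to the required homotopy. ∎

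### 4.2. Proof of Corollary D

Let $f$ be the given intrinsic isometry. The limit sets have zero area by the solution of the Ahlfors measure conjecture [Ca, Ag, CG], and $F$ is quasisymmetric. By Theorem C, it suffices to show that $f(x_n)\to F(\xi)$ whenever $x_n\in S_1$ tends to $\xi\in\Lambda_1$. We may pass to subsequences.

Fix $\varepsilon>0$ below the Margulis constant. For a parabolic fixed point $p$ of $\Gamma_i$, let $B_i(p)$ be the horoball of points moved at most $\varepsilon$ by some parabolic element fixing $p$. For each $i$ these horoballs are disjoint. So only finitely many have Euclidean diameter above any given positive number.

By theorems of Ahlfors and Thurston, $S_1/\Gamma_1$ is a complete hyperbolic surface of finite area whose cusps have parabolic holonomy (see [Ma, Chapter 3]). So there is a compact set $Q\subset S_1$ such that each point outside $\Gamma_1Q$ is moved an intrinsic distance at most $\varepsilon$ by a parabolic element of $\Gamma_1$.

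Suppose first that $x_n\in\gamma_nQ$ with $\gamma_n\in\Gamma_1$. Along a subsequence, $\gamma_n\to\xi$ locally uniformly on $\mathbb S^2$ minus a point. Then $F\gamma_nF^{-1}\to F(\xi)$ locally uniformly on $\mathbb S^2$ minus a point, and hence on $\mathbb H^3$. Since $f(x_n)\in F\gamma_nF^{-1}(f(Q))$, we get $f(x_n)\to F(\xi)$.

Otherwise we may assume $x_n\notin\Gamma_1Q$. Since $f$ is an equivariant intrinsic isometry, there are points $p_n$ with $x_n\in B_1(p_n)$ and $f(x_n)\in B_2(F(p_n))$.

- If the $p_n$ are distinct, both sequences of horoballs shrink. So $p_n\to\xi$ and $f(x_n)\to F(\xi)$.
- If $p_n=p$ is constant, then $p=\xi$. The points $f(x_n)$ leave every compact subset of $\mathbb H^3$ while staying in $B_2(F(p))$, so they tend to $F(p)$. ∎

### 4.3. Proof of Corollary E

Let $\Lambda$ be a quasicircle, $H$ its convex hull, and $C$ the convex set bounded by its two surfaces of curvature $K$.

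*The set $C$ lies within bounded distance of $H$.* We may assume $K>-1$. Suppose a point $x\in C$ has $d(x,H)=t>1$. Let $\Pi$ be the plane orthogonal to the shortest segment from $H$ to $x$, at distance 1 from $H$. The part of $C$ beyond $\Pi$ is compact. At its farthest point from $\Pi$, both principal curvatures are at least $\tanh(t-1)$. The Gauss equation gives $\tanh^2(t-1)\le1+K<1$, which bounds $t$.

So $C$ lies in the interior of the closed $R$-neighbourhood $N$ of $H$, for some $R$. Let $\Omega$ be a component of $\mathbb S^2\setminus\Lambda$, with its Poincaré metric. Let $\Sigma_N,\Sigma_C,\Sigma_H$ be the boundary components facing $\Omega$, with their path metrics.

By the Sullivan–Epstein–Marden theorem [EM, Chapter 2], the projections $\Omega\to\Sigma_N$ and $\Omega\to\Sigma_H$ are quasi-isometries. Hence so is the projection $\Sigma_N\to\Sigma_H$. It is within distance $R$ of the composition of the 1-Lipschitz projections
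$$\Sigma_N\to\Sigma_C\to\Sigma_H.$$
The first of these is onto, so it too is a quasi-isometry. We obtain a quasi-isometry $\Omega\to\Sigma_C$ that extends continuously by the identity on $\Lambda$.

Now suppose that $\Lambda_1,\Lambda_2$ have the same gluing map. Then the intrinsic isometries between their corresponding discs agree at infinity. They define an orientation-preserving homeomorphism $f:\widehat S_1\to\widehat S_2$ fixing $0,1,\infty$.

By the preceding paragraphs, $f|_{\Lambda_1}$ is the boundary map of a quasi-isometry $\Omega_1\to\Omega_2$. Quasi-isometries of the hyperbolic plane have quasisymmetric boundary maps, and so do Riemann maps of quasidiscs. Hence $f|_{\Lambda_1}$ is quasisymmetric.

Quasicircles have zero area, so Theorem C shows that $f$ is induced by a Möbius transformation. This transformation fixes three points, so $\Lambda_1=\Lambda_2$. ∎

## 5. Existence in Theorem B

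The necessity of the curvature bound, and existence when $M$ is a ball, are Alexandrov's theorems [Al, Chapter XII]. For other $M$ we argue by approximation, as in [Al] and [Sl]. Put $\Gamma=\pi_1M$ and $X=\partial\widetilde M$. Either $M$ is a solid torus, or $\Gamma$ is nonelementary and all boundary components have genus at least 2.

We use three known results.

- **(F1)** A metric of curvature $\ge-1$ on a closed surface is a uniform limit of distance functions of smooth Riemannian metrics of curvature $>-1$ (see [Ri, Sl]).
- **(F2)** Every smooth metric of curvature $>-1$ on $\partial M$ is induced by a hyperbolic metric on $M$ with smooth, strictly convex boundary [La, Sc].
- **(F3)** For nonelementary $\Gamma$, the map sending a marked convex cocompact structure to the marked hyperbolic metric on the boundary of its convex core is proper ([BC]; see [Sc, §7]).

We also use the standard stability of convex cocompact groups. Along a convergent sequence of such structures, after conjugation, the holonomies and limit sets converge, and the orbit maps are quasi-isometric embeddings with uniform constants.

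The next lemma is a version of Alexandrov's convergence theorem. We include a proof in order to cover flat limits.

**Lemma 5.1.** *Let $C_n$ be 3-dimensional convex sets with smooth boundary, converging to a convex set $C$ in the local Hausdorff sense. For $z,w\in\mathbb H^3\setminus C$,*
$$d_{S_n}(r_nz,r_nw)\longrightarrow d_S(rz,rw)\quad\text{in }[0,\infty].$$

*Proof.* Note that $\pi_n\to\pi$ locally uniformly on $\mathbb H^3$.

*Upper bound.* Let $c$ be a rectifiable path in $S$ from $rz$ to $rw$. Place the origin in the relative interior of $C$. If $\dim C=3$, put $c_\varepsilon=(1+\varepsilon)c$. If $\dim C=2$, put
$$c_\varepsilon=(1+\varepsilon)c+\varepsilon\sigma(c)e.$$
Here $e$ is a unit normal to the plane of $C$, and $\sigma$ is the Euclidean distance to the rim, signed according to the side. For small $\varepsilon>0$, the path $c_\varepsilon$ lies in $\mathbb H^3\setminus C$, and its length tends to that of $c$.

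Let $z_\varepsilon$ be the point of $[\pi z,z]$ at distance $\varepsilon$ from $C$. Join it to the initial point of $c_\varepsilon$ by a segment, and do likewise for $w$. The lengths of these segments tend to 0. They miss $C$, because their interiors lie strictly outside the support planes orthogonal to $[\pi z,z]$ and $[\pi w,w]$.

Fix $\varepsilon$. For large $n$ the resulting path misses $C_n$. Its ends can be joined to $[\pi_nz,z]$ and $[\pi_nw,w]$ by segments outside $C_n$ whose lengths tend to 0. Project by $r_n$, let $n\to\infty$, and then let $\varepsilon\to0$. This gives $\limsup d_{S_n}(r_nz,r_nw)\le\operatorname{length}(c)$.

*Lower bound.* Suppose the distances tend to $\ell<\infty$ along a subsequence. Shortest paths $c_n$ then subconverge to a path $c$ in $\iota(S)$ from $\pi z$ to $\pi w$, of length at most $\ell$. We must lift it to a path in $S$ from $rz$ to $rw$.

This is immediate if $\dim C=3$. It is also possible if $c$ meets the rim, since we may change sides there.

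Otherwise $c$ lies in the relative interior of the flat set $C$. Limits of support planes are support planes. So, for large $n$, each outward normal to $C_n$ along $c_n$ is close to one of the two normals to the plane of $C$. By continuity it is the same one all along $c_n$. At the endpoints these normals point to $z$ and $w$. Thus $rz$ and $rw$ lie on the same side, and $c$ lifts. ∎

Let $m$ have curvature $\ge-1$. Choose $m_n\to m$ by (F1), and realizations $(\rho_n,C_n,j_n)$ by (F2). We use the same letters for the lifted path metrics on $X$.

All sufficiently small $m$-balls in $\partial M$ lie in embedded discs. So, for large $n$, shortest paths for $m$ and $m_n$ between nearby points are homotopic relative to their endpoints. Subdividing paths gives three facts:

- $m_n\to m$ uniformly on compact subsets of each component of $X$;
- each free homotopy class in $\partial M$ has bounded $m_n$-length;
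- the systoles of the $m_n$ are bounded away from 0.

Let $D$ bound the diameters of the components of $(\partial M,m_n)$.

**Lemma 5.2.** *After conjugating and passing to a subsequence:*

1. *$\rho_n$ converges to a discrete faithful $\rho$, and the orbit maps are quasi-isometric embeddings with uniform constants;*
2. *$C_n$ converges to a $\rho$-invariant convex set $C$ with compact quotient;*
3. *$j_n(x)$ is bounded in $\mathbb H^3$ for every $x\in X$.*

*Proof.* *Nonelementary case.* Let $H_n\subset C_n$ be the convex hull of the limit set. Nearest-point projection is a 1-Lipschitz map from $(\partial M,m_n)$ onto the boundary of the convex core, compatible with the markings. So every fixed curve has bounded length on the core boundaries. These boundaries therefore stay in a compact subset of Teichmüller space. Now (F3) gives (1), and $H_n$ converges to the hull $H$ of the limit set of $\rho$.

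Suppose a point of $\partial M$ is at distance $t>D$ from the $n$-th core. By (R1), its component projects onto a closed hyperbolic surface of diameter at most $D/\cosh(t-D)$. Such a surface has area at least $4\pi$, hence diameter at least 1. So $t$ is uniformly bounded, and $C_n$ lies in a uniform neighbourhood of $H_n$. A subsequential limit $C$ contains $H$ and lies in a bounded neighbourhood of it. This gives (2).

The first homology of a boundary component has image of rank at least its genus in $H_1(M;\mathbb Q)$. So the stabilizer of the component of $X$ containing $x$ is not cyclic. It therefore contains elements $\gamma_1,\gamma_2$ whose $\rho$-images are loxodromic without a common fixed point. The displacements
$$d\bigl(j_nx,\rho_n(\gamma_k)j_nx\bigr)\le m_n(x,\gamma_kx),\qquad k=1,2,$$
are bounded. So $j_nx$ stays within bounded distance of both axes. This gives (3).

*Solid torus.* Let $\gamma$ generate $\Gamma$, and fix $x_0\in X$. Conjugate so that $\rho_n(\gamma)$ has a fixed axis $H$, and $j_n(x_0)$ projects to a fixed point of $H$. Let $\ell_n$ be the translation length of $\rho_n(\gamma)$, and let $R_n$ be the maximal distance from a point of $C_n$ to $H$.

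The lengths $\ell_n\le m_n(x_0,\gamma x_0)$ are bounded. A meridian of bounded length lifts to a loop winding around $H$. Any such loop that stays at distance at least $t$ from $H$ has length at least $2\pi\sinh t$. Together with the diameter bound, this bounds $R_n$.

Projecting the boundary of the tube of radius $R_n$ onto $S_n$ gives
$$\operatorname{Area}(\partial M,m_n)\le2\pi\ell_n\sinh R_n\cosh R_n.$$
The left side is bounded away from 0, by Loewner's systolic inequality. So $\ell_n$ and $R_n$ are bounded away from 0 and $\infty$. Statements (1)–(3) follow, and the limit $C$ has dimension at least 2 because it strictly contains $H$. ∎

*End of the proof of Theorem B.* The maps $u_n=j_n^{-1}\circ r_n$ are defined on any compact subset of $\mathbb H^3\setminus C$, for large $n$. Since $X/\Gamma$ is compact, (1) and (3) show that the $j_n$ are uniformly proper. So, for each $z$, the points $u_n(z)$ stay in a compact subset of $X$.

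We also have $m_n(u_nz,u_nz')\le d(z,z')$ whenever $[z,z']$ misses $C_n$. A diagonal argument therefore gives a locally uniform subsequential limit $u:\mathbb H^3\setminus C\to X$. It is equivariant, and Lemma 5.1 gives
$$m(u(z),u(w))=d_S(rz,rw).$$
Thus $u=v\circ r$ for an equivariant distance-preserving map $v:(S,d_S)\to(X,m)$.

To see that $v$ is onto, take $x\in X$. Let $z_n$ be the point at distance 1 on the normal ray to $C_n$ at $j_n(x)$. By (3), a subsequence converges to a point $z$ with $d(z,C)=1$. Then $u(z)=\lim u_n(z_n)=x$. Hence $(\rho,C,j)$, with $j=v^{-1}$, is a realization of $m$. Its uniqueness was proved in §4.1.

Suppose $\dim C=3$. Since $C$ is contractible, $j$ extends to an equivariant map $\widetilde M\to C$. This gives a homotopy equivalence $M\to C/\rho(\Gamma)$ that is a homeomorphism on the boundary. By Waldhausen's theorem, such a map between compact orientable irreducible 3-manifolds with nonempty boundary is homotopic, relative to the boundary, to a homeomorphism [He, Theorem 13.6]. Pulling back the metric gives a hyperbolic metric on $M$ with convex boundary that induces $m$. It is unique up to isotopy relative to $\partial M$, by Theorem A and the remark following it.

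Finally, any such metric on $M$ gives a 3-dimensional realization. By uniqueness of realizations, none exists when $\dim C=2$. ∎
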